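# The Astala–Iwaniec–Martin–Onninen conjecture on extremal mappings of finite distortion

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the boundary value problems for $L^p$ mean distortion ($1<p<\infty$) and for exponential distortion have a unique homeomorphic minimiser whenever they have a competitor of finite energy. The minimiser is a smooth diffeomorphism onto the target. This holds between arbitrary Jordan domains, with any smooth weight. For a general smooth convex energy with positive derivative on the disk, the same conclusion holds exactly when some competitor of finite energy is locally quasiconformal. An example shows that this condition can fail, so the conjecture is false in its most general form.

## 1. Introduction

Let $X,Y\subset\mathbb C$ be bounded Jordan domains, and let $\eta$ be smooth and positive near $\overline X$. Throughout,
$$\Psi\in C^\infty[1,\infty),\qquad \Psi>0,\quad \Psi'>0,\quad \Psi''\ge0 .$$
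A homeomorphism $g\in W^{1,1}_{\rm loc}(X)$ has *finite distortion* if $J_g\ge0$ a.e. and $Dg=0$ a.e. on $\{J_g=0\}$. Put
$$K_g=\frac{|g_z|^2+|g_{\bar z}|^2}{|g_z|^2-|g_{\bar z}|^2},\qquad E(g)=\int_X\Psi(K_g)\,\eta ,$$
with $K_g=1$ where $Dg=0$. Given an orientation-preserving homeomorphism $\phi:\partial X\to\partial Y$, let $\mathcal H(\phi)$ be the class of homeomorphic extensions $g:\overline X\to\overline Y$ of finite distortion with $E(g)<\infty$.

Astala, Iwaniec, Martin and Onninen conjectured that minimisers of $E$, with $\eta\equiv1$, are $C^{1,\alpha}$ diffeomorphisms ([2, Conjecture 13.1], [1, Conjecture 21.2.1]). The stronger form of the conjecture says that on the disk a minimiser exists, is unique, and is a diffeomorphism [15, Conjecture 1.1]. The case $\Psi(t)=t^p$ was singled out by Iwaniec, Martin and Onninen [11]; see [12, Conjecture 1.1].

### Previous results

* For $\Psi(t)=t$ on the disk, the minimiser is the inverse of a harmonic diffeomorphism [2].
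* For $\Psi(t)=t^p$, Martin and Yao proved smoothness assuming $K_f\in L^r_{\rm loc}$ for some $r>p+1$ [12]. In [15] they obtained a minimiser in an enlarged class which is a diffeomorphism *onto its image*. They left open whether its inverse can collapse continua ("hairs") to boundary points. So the existence of a minimiser in $\mathcal H(\phi)$ remained open.
* For $\Psi(t)=e^{pt}$, they proved that a minimiser is a diffeomorphism under a higher integrability assumption or a Hamilton sequence condition [14].
* They solved both problems on analytically finite Riemann surfaces [14, 16], where there is no boundary and the space of quadratic differentials has finite dimension.
* Guerra and Tione [8] treated energies of linear growth. They proved that orientation-preserving stationary points of the inverse problem are $C^1$, and that homeomorphic ones are diffeomorphisms off a discrete set.

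### New results

**Theorem 1.** *Assume that either*

* **(A)** *$\Psi'$ is unbounded, or*
* **(B)** *$X$ is convex and $\eta\equiv1$.*

*Assume also that $\mathcal H(\phi)\ne\emptyset$ and that one of the following holds:*

* **(i)** *$\Psi(2t)\le C\Psi(t)$, for example $\Psi(t)=t^p$;*
* **(ii)** *$\Psi(t)=\exp(pt^\alpha)$ with $p>0$ and $\alpha\ge1$;*
* **(iii)** *$\mathcal H(\phi)$ contains a locally quasiconformal map.*

*Then $E$ has a unique minimiser $f$ in $\mathcal H(\phi)$, and $f$ is a $C^\infty$ diffeomorphism of $X$ onto $Y$. The inverse $h=f^{-1}$ has holomorphic Ahlfors–Hopf differential*
$$\Phi=2\,\Psi'(K_h)\,\eta(h)\,h_w\overline{h_{\bar w}} .\tag{1.1}$$

Condition (iii) is clearly necessary for the conclusion. On the disk it holds for every $\Psi$ when $\phi$ is quasisymmetric. Case (A) needs no convexity or boundary regularity, in contrast with the Radó–Kneser–Choquet theorem for $\Psi(t)=t$.

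**Theorem 2.** *Let $X=Y=\mathbb D$ and $\eta\equiv1$. There are $\Psi$ and $\phi$ such that $E$ attains its minimum on $\mathcal H(\phi)$, but every map in $\mathcal H(\phi)$ has unbounded distortion in $\{|z|<1/2\}$. In particular, no minimiser is a $C^1$ diffeomorphism.*

**Corollary 3.** *Let $f:R\to S$ be a homeomorphism of finite distortion between arbitrary Riemann surfaces, where $R$ carries a smooth conformal metric. Suppose that $f$ has locally finite energy and minimises it under compactly supported changes. Suppose that $\Psi'$ is unbounded or the metric is flat. If (i) or (ii) holds, or if $f$ is locally quasiconformal, then $f$ is a $C^\infty$ diffeomorphism.*

The corollary follows by applying Theorem 1 to a small coordinate disk $X$ and $Y=f(X)$.

### Method

We first prescribe $\phi$ at finitely many points, and then let these points become dense. The main step is a compactness theorem (Proposition 9): smooth solutions can degenerate only by collapsing an *entire* vertical line of the limiting differential. In particular, a hair cannot have a tip. A weighted form of the Reich–Strebel inequality [18] bounds the differentials, excludes collapsed lines, and gives uniqueness.

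Reich–Strebel inequalities were applied to mean distortion in [13]. Lemma 7 is a variant of the regularity argument in [12, 14]. A scalar equation in natural coordinates, akin to (4.2), is used for a different energy in [17]. Our propagation arguments are in the spirit of Bony's maximum principle [3]. The use of Runge's theorem in Theorem 2 is inspired by [4].

## 2. Polygons and a comparison inequality

By Carathéodory's theorem and conformal invariance we may take $Y=\mathbb D$. We write $\|\Phi\|=\int_{\mathbb D}|\Phi|$ and $\mu_g=g_{\bar z}/g_z$.

### 2.1. Notation

Define $s_g\ge0$ by $K_g=\cosh s_g$, so that $e^{s_g}$ is the ratio of the singular values of $Dg$. Put $F(s)=\Psi(\cosh s)$. Then
$$F'(s)\ge\Psi'(1)\sinh s,\qquad F''(s)\ge F'(s)\coth s.$$
Hence $F$ is a strictly convex function of $e^s$:
$$F(t)-F(s)\ge F'(s)(e^{t-s}-1),\quad\text{with equality only if }t=s.\tag{2.1}$$

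We also use *barrier profiles* $\Psi_k$, $k\ge2$. The function $\Psi_k$ equals $\Psi$ on $[1,k]$, is smooth and convex on $[1,k+1)$, and is finite and continuous at $k+1$, where $\Psi_k'\to\infty$. It is $+\infty$ beyond $k+1$. The definitions and inequalities of this section apply to these profiles as well.

Suppose $g:X\to\mathbb D$ is a homeomorphism of finite distortion with $K_g\in L^1$. Then $g^{-1}$ has finite distortion, satisfies Lusin's condition (N), and obeys $\int|Dg^{-1}|^2=2\int K_g$; see [10]. In particular, $J_g>0$ a.e., and we may change variables by $g^{-1}$.

Let $P\subset\partial\mathbb D$ be finite, with $|P|\ge4$. Let $\mathcal A_P$ be the class of such maps $g$ for which $g^{-1}$ extends continuously to $\overline{\mathbb D}$, is monotone from $\partial\mathbb D$ onto $\partial X$, and equals $\phi^{-1}$ on $P$. Here *monotone* means a uniform limit of orientation-preserving homeomorphisms. Thus $\mathcal H(\phi)\subset\mathcal A_P$.

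Let $Q_P$ be the space of quadratic differentials $\Phi\,dw^2$ that are real along $\partial\mathbb D$ and holomorphic on $\overline{\mathbb D}$, except for at most simple poles in $P$. It has real dimension $|P|-3$.

A locally quasiconformal map $f\in\mathcal A_P$ is *critical* if the expression (1.1) for $h=f^{-1}$ belongs to $Q_P$. In that case
$$|\Phi|=F'(s_h)\,\eta(h)J_h,\qquad \|\Phi\|=\int_XF'(s_f)\,\eta.\tag{2.2}$$
Away from the zeros of $\Phi$ we use natural coordinates $x+iy=\int\sqrt\Phi\,dw$. With $s=s_h$, formula (1.1) says that
$$h^*(\eta|dz|^2)=a^2dx^2+b^2dy^2,\qquad a^2=\frac{e^{s}}{F'(s)},\quad b^2=\frac{e^{-s}}{F'(s)}.\tag{2.3}$$

### 2.2. Trajectories

We recall some facts from [19]. Let $\Phi\not\equiv0$ be holomorphic in $\mathbb D$. Geodesics of the metric $|\Phi||dw|^2$ are the unique shortest paths between their points. A *vertical line* is an inextendible path made of vertical trajectories, joined at zeros without backtracking. It is a geodesic, so it is simple and leaves every compact set at both ends. A horizontal and a vertical trajectory meet at most once.

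If $\Phi\in Q_P$, every vertical line has endpoints on $\partial\mathbb D$. All but finitely many trajectories are *regular*: they are crosscuts meeting $\partial\mathbb D$ orthogonally, at points that are neither zeros nor in $P$. The regular vertical trajectories fill finitely many Euclidean rectangles, and so do the regular horizontal ones.

**Lemma 4.** *Let $0\ne\Phi\in Q_P$.*

1. *A vertical line has distinct endpoints, and each open arc of $\partial\mathbb D$ between them contains at least two points of $P$.*
2. *If a regular horizontal and a regular vertical trajectory meet, each of the four open arcs between their endpoints contains a point of $P$.*

*Proof.* Each region cut out by these curves is a polygon with horizontal and vertical sides. Its angles $\vartheta_j$ are positive multiples of $\pi/2$, and Gauss–Bonnet gives $\sum(\pi-\vartheta_j)\ge2\pi$. So it has at least four right angles. The curves account for at most two of these in case 1, and three in case 2. Any other right angle is a pole of $\Phi$. ∎

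**Lemma 5.** *Let $f$ be critical with $\Phi\not\equiv0$, and let $c\in\partial X$. The regular vertical trajectories $\beta$ for which $h(\beta)$ ends at $c$ cover a set of area zero.*

*Proof.* For large $R$, the function $\varrho(z)=\big(|z-c|\log(R/|z-c|)\big)^{-1}$ lies in $L^2(X)$. Every curve ending at $c$ has infinite $\varrho$-length. Since $b\le a$,
$$\iint\varrho(h)^2|h_y|^2\,dx\,dy\le\int_X\varrho^2<\infty.$$
So $h(\beta)$ has finite $\varrho$-length for almost every $\beta$. ∎

### 2.3. The comparison inequality

**Lemma 6.** *Let $f\in\mathcal A_P$ be critical with $\Phi\not\equiv0$, and let $g\in\mathcal A_P$. Assume that $f$ is a smooth diffeomorphism, or that both maps are quasiconformal. Let $\mathbf e$ be a unit vector of maximal stretch for $Df$, and put*
$$\Delta=e^{-s_f}\,\frac{|Dg\,\mathbf e|^2}{J_g}\le e^{s_g-s_f}.$$
*Then, for every bounded Borel function $\varepsilon$ on $\mathbb D$,*
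$$\int_{\mathbb D}(1-e^{-\varepsilon})|\Phi|\le\int_X(e^{\varepsilon\circ g}\Delta-1)F'(s_f)\,\eta.\tag{2.4}$$
*For compact $B\subset\mathbb D$, let $B^*$ be the union of the regular vertical trajectories $\beta$ such that $h(\beta)$ meets $g^{-1}(B)$. Then*
$$\int_B|\Phi|-2\int_{B^*}|\Phi|\le\int_X(\Delta-1)F'(s_f)\,\eta.\tag{2.5}$$

*Proof.* Put $\xi=f\circ g^{-1}\in W^{1,2}_{\rm loc}$ and $\lambda=|\partial_x(x\circ\xi)|$.

Let $\gamma$ be a regular horizontal trajectory, and let $\beta$ be a regular vertical trajectory crossing it. By Lemma 5, after discarding a null set of $\beta$, the ends of $h(\beta)$ are not in $\phi^{-1}(P)$. By Lemma 4 and monotonicity, the crosscuts $h(\beta)$ and $g^{-1}(\gamma)$ of $X$ then have alternating endpoints. So they meet, that is, $\xi(\gamma)$ meets $\beta$. If $\beta\not\subset B^*$, then $\xi(\gamma\setminus B)$ meets $\beta$.

The map $\xi$ is locally absolutely continuous on almost every $\gamma$. Summing over the vertical rectangles gives $\int_{\gamma\setminus B}\lambda\,dx\ge\operatorname{length}(\gamma\setminus B^*)$. Integrating over $\gamma$,
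$$\int_{\mathbb D\setminus B}\lambda|\Phi|\ge\|\Phi\|-\int_{B^*}|\Phi|.\tag{2.6}$$

By (2.3), the gradient of $x\circ f$ is orthogonal to $\mathbf e$ and has squared length $\eta e^{-s_f}F'(s_f)$. The chain rule therefore gives
$$\lambda^2|\Phi|\le|\nabla_w(x\circ\xi)|^2=\big(\Delta F'(s_f)\eta\big)\circ g^{-1}\cdot J_{g^{-1}}\quad\text{a.e.}\tag{2.7}$$
For (2.4), take $B=\emptyset$ in (2.6), and use $2\lambda\le e^{-\varepsilon}+e^\varepsilon\lambda^2$ together with (2.7) and (2.2). For (2.5), use $2\lambda\le1+\lambda^2$ in the same way. ∎

Combining (2.4) with (2.1), we obtain, whenever $s_g+\varepsilon\circ g\ge0$,
$$E(f)+\int_{\mathbb D}(1-e^{-\varepsilon})|\Phi|\le\int_XF(s_g+\varepsilon\circ g)\,\eta.\tag{2.8}$$
This also holds when $\Phi\equiv0$, since $f$ is then conformal.

## 3. Smooth critical maps for barrier profiles

Put
$$\tau=\frac{2\Psi'(K_f)\,\overline{\mu_f}}{1-|\mu_f|^2},\qquad\text{so that }|\tau|=F'(s_f).$$
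Stationarity under variations of $X$ is expressed by the distributional equation
$$(\eta\tau)_{\bar z}=\eta\,\big(F(s_f)\big)_z.\tag{3.1}$$
Stationarity under variations of $\mathbb D$ says that (1.1) is holomorphic. For a smooth diffeomorphism the two conditions are equivalent, since every compactly supported variation is of both kinds.

**Lemma 7.** *For any profile, let $f$ be a locally quasiconformal homeomorphism with $\tau\in L^1_{\rm loc}$ that satisfies (3.1). Then $\tau$ is smooth and $f$ is a smooth diffeomorphism.*

*Proof.* The map $\mu\mapsto\tau$ is a diffeomorphism from an open disk onto $\mathbb C$. So $F(s)=G(\tau)$ with $G$ smooth and $|\nabla G|=F'/F''\le\tanh s$. Work in a region where $s_f\le S$. There $G(\tau)$ is bounded.

For a cutoff function $\chi$, equation (3.1) gives
$$\chi\eta\tau=\mathcal S\big(\chi\eta G(\tau)\big)+\mathcal C\big(\chi_{\bar z}\eta\tau-(\chi\eta)_zG(\tau)\big),$$
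where $\mathcal S$ and $\mathcal C$ are the Beurling and Cauchy transforms. Iterating, $\tau\in L^r_{\rm loc}$ for all $r<\infty$.

Choose $r>2$ with $\|\mathcal S\|_{L^r}\tanh S<1$. The Cauchy term is in $W^{1,r}(\mathbb C)$. Writing $\delta_v$ for the difference under translation by $v$, we get
$$\|\delta_v(\chi\eta\tau)\|_r\le\|\mathcal S\|_{L^r}\tanh S\,\|\delta_v(\chi\eta\tau)\|_r+C|v|.$$
Hence $\tau\in W^{1,r}_{\rm loc}$, so $\tau$ is Hölder continuous. It solves
$$\tau_{\bar z}-G_\tau\tau_z-G_{\bar\tau}\overline{\tau_{\bar z}}=-\tau\eta_{\bar z}/\eta.$$
This system is elliptic because $|G_\tau|+|G_{\bar\tau}|<1$. By Schauder theory $\tau$ is smooth, and hence so is $\mu_f$. A homeomorphic solution of a Beltrami equation with smooth coefficient is a smooth diffeomorphism [1]. ∎

**Proposition 8.** *Fix $P$. For all large $k$ there is a smooth diffeomorphism in $\mathcal A_P$ that is critical for $\Psi_k$. Its energy and the norm of its differential are bounded independently of $k$.*

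*Proof.* Fix a quasiconformal $g_0\in\mathcal A_P$ and take $k>\|\cosh(s_{g_0}+1)\|_\infty$. By compactness of normalised quasiconformal maps and polyconvexity, the $\Psi_k$-energy has a minimiser $f\in\mathcal A_P$.

*The minimiser is critical.* Let $\mathcal B$ be the convex set of Beltrami coefficients on $X$ with $K(\mu)\le k+1$. The functional $I(\mu)=\int\Psi_k(K(\mu))\eta$ is convex on $\mathcal B$. Let $f^\mu:X\to\mathbb D$ be the quasiconformal map with coefficient $\mu$ that agrees with $\phi$ at three chosen points of $\phi^{-1}(P)$. Let $\Lambda(\mu)\in\mathbb R^{|P|-3}$ record the images of the other points.

By Ahlfors–Bers theory [6], $\Lambda$ is $C^1$, and for every covector $\ell\ne0$ there is $0\ne\Phi\in Q_P$ with
$$\ell\cdot D\Lambda(\mu_f)\nu=2\operatorname{Re}\int_X\nu\,\Phi(f)f_z^2 .$$

The origin is not interior to the convex set
$$\big\{\big(D\Lambda(\mu_f)(\mu-\mu_f),\,r\big):\ \mu\in\mathcal B,\ r>I(\mu)-I(\mu_f)\big\}.$$
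Otherwise there would be a simplex in $\mathcal B\cap\{I<I(\mu_f)\}$ that $\mu\mapsto D\Lambda(\mu_f)(\mu-\mu_f)$ maps bijectively onto a neighbourhood of $0$. By degree theory, for small $t>0$ some $\mu$ in this simplex would satisfy $\Lambda(\mu_f+t(\mu-\mu_f))=\Lambda(\mu_f)$. By convexity of $I$, this contradicts minimality.

A supporting hyperplane now gives $(\ell,\ell_0)\ne0$, with $\ell_0\ge0$, such that $\mu_f$ minimises
$$\ell_0I(\mu)+2\operatorname{Re}\int_X\mu\,\Phi(f)f_z^2$$
over $\mathcal B$. Here $\Phi=0$ if $\ell=0$. If $\ell_0=0$, then $f$ is a Teichmüller map of the polygon with $K_f\equiv k+1$. Since $K_{g_0}<k$, this contradicts Teichmüller's theorem. So we may take $\ell_0=1$.

The minimisation is pointwise. Because $\Psi_k'$ blows up at $k+1$, the minimum is interior a.e. Thus
$$\Phi(f)f_z^2=-\frac{2\eta\,\Psi_k'(K_f)\,\overline{\mu_f}}{(1-|\mu_f|^2)^2},$$
which is (1.1) written in terms of $f$. So $f$ is critical, and $\tau\in L^1$ by (2.2).

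*The minimiser is smooth.* We may assume $\Phi\not\equiv0$. Let $\gamma_t(z)=z+t\zeta(z)$ with $\zeta\in C_c^\infty(X)$. Apply (2.8) with $g=f\circ\gamma_t^{-1}$ and $\varepsilon\circ f=s_f-s_g\circ\gamma_t$. Using (2.2), we get
$$\int_X(1-e^{-\varepsilon\circ f})F'(s_f)\eta\le\int_XF(s_f)\big(\eta(\gamma_t)J_{\gamma_t}-\eta\big).$$
Both sides vanish at $t=0$. Also $|\varepsilon|\le C|t|$, and
$$\partial_t(\varepsilon\circ f)\big|_{t=0}=2\operatorname{Re}\big(\zeta_{\bar z}\,\overline{\mu_f}/|\mu_f|\big)\quad\text{a.e.}$$
Differentiating gives $\operatorname{Re}\int\eta\tau\zeta_{\bar z}=\operatorname{Re}\int F(s_f)(\eta\zeta)_z$ for all complex $\zeta$. This is (3.1), so Lemma 7 applies.

The uniform bounds follow from (2.8) with $g=g_0$ and $\varepsilon\equiv1$. ∎

## 4. The compactness theorem

**Proposition 9.** *Assume (A) or (B). Let $P_1\subseteq P_2\subseteq\cdots$, and let $f_n\in\mathcal A_{P_n}$ be smooth critical diffeomorphisms, either all for $\Psi$ or for profiles $\Psi_{k_n}$ with $k_n\to\infty$. Suppose their energies are bounded and their differentials $\Phi_n$ are locally bounded.*

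*Then, along a subsequence, $h_n=f_n^{-1}\to h$ uniformly on $\overline{\mathbb D}$ and $\Phi_n\to\Phi$ locally uniformly, and one of the following holds.*

1. *$\Phi\not\equiv0$, and $h$ is constant on a vertical line of $\Phi$.*
2. *$h:\mathbb D\to X$ is a smooth diffeomorphism satisfying (1.1) for $\Psi$. If $\Phi\not\equiv0$, then $f_n\to h^{-1}$ in $C^\infty_{\rm loc}$ off a discrete set.*

The proof occupies this section.

The $h_n$ are open maps with bounded Dirichlet energy, monotone boundary values and a three-point normalisation. By the Courant–Lebesgue lemma they are equicontinuous on $\overline{\mathbb D}$. This gives the convergent subsequence.

By (1.1), $|(h_n)_{\bar w}|^2\le C|\Phi_n|$. If $\Phi\equiv0$, then $h$ is holomorphic, hence conformal onto $X$, and alternative 2 holds. So assume that $\Phi\not\equiv0$ and that alternative 1 fails. The same bound and the Calderón–Zygmund inequality show that $J_{h_n}$ is bounded in $L^2_{\rm loc}$.

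Write $s_n=s_{h_n}$ and $\mathbb D^*=\mathbb D\setminus\{\Phi=0\}$. In formulas involving $h_n$, the coordinates $(x,y)$ are natural coordinates of $\Phi_n$. On $\mathbb D^*$ we choose them to converge locally smoothly to those of $\Phi$. We suppress the dependence of the profile on $n$, since on any bounded range of $s$ it agrees with $\Psi$ for large $n$.

### 4.1. Two equations

Put $q=F''/F'\ge\coth s$ and
$$N(s)=\frac12\int_1^se^{-t}(q+1)\,dt,\qquad M(s)=\frac12\int_1^se^{t}(q-1)\,dt,\qquad\kappa=\frac{N'}{M'}.$$
Then
$$e^{-s}\le N'\le M'\le e^{2s}N'.\tag{4.1}$$
Regard $a$ and $b$ in (2.3) as functions of $s$. Then $N'=-b'/a$ and $M'=-a'/b$.

Let $\mathsf k$ be the curvature of $\eta|dz|^2$, which is bounded on $\overline X$. Gauss's formula $-\mathsf k\,ab=(b_x/a)_x+(a_y/b)_y$ becomes
$$N(s_n)_{xx}+M(s_n)_{yy}=\mathsf k(h_n)\,ab.\tag{4.2}$$
If $\eta\equiv1$, we also have
$$(h_n)_{yy}+\kappa(s_n)\,(h_n)_{xx}=0,\qquad0<\kappa\le1.\tag{4.3}$$
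Indeed, differentiating $|h_x|^2=a^2$, $|h_y|^2=b^2$ and $h_x\cdot h_y=0$ shows that $aa'h_{yy}+bb'h_{xx}$ is orthogonal to both $h_x$ and $h_y$.

In the coordinate $w$, with $u_n=N(s_n)$, equation (4.2) reads
$$\operatorname{div}(A_n\nabla u_n)=r_n,\qquad r_n=(\mathsf k\eta)(h_n)J_{h_n}=\frac{\mathsf k(h_n)|\Phi_n|}{F'(s_n)}.\tag{4.4}$$
The symmetric matrix $A_n$ has eigenvalues $1$ and $1/\kappa\in[1,e^{2s_n}]$. At the zeros of $\Phi_n$ we have $s_n=0$ and $u_n\to-\infty$.

The weak maximum principle needs only the lower bound $A_n\ge I$. If $u_n\le m$ on $\partial\Omega$, it gives
$$u_n\le m+C|\Omega|^{1/2}\|r_n\|_{L^2(\Omega\cap\{u_n>m\})}\quad\text{in }\Omega.\tag{4.5}$$
The same holds for $-u_n$ if $\overline\Omega$ contains no zero of $\Phi_n$.

On $\{s_n>t\}$, with $t\ge1$, we have locally $|r_n|\le Ce^{-t}$. Also $N(t+1)-N(t)\ge\frac12e^{-t}$. So for open sets $\Omega$ of sufficiently small area in a fixed compact subset of $\mathbb D$,
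$$s_n\le t\ \text{ on }\partial\Omega\quad\Longrightarrow\quad s_n\le t+1\ \text{ in }\Omega.\tag{4.6}$$
This holds for each $t\ge1$ and all large $n$, and the area threshold does not depend on $t$.

### 4.2. The singular set

Fix $t\ge1$ and work on compact subsets of $\mathbb D^*$. By (2.2), $1/s_n\le C(1+J_{h_n})$. Also $N(s)=\frac12\log s+O(1)$ as $s\to0$. So $(N(t)-u_n)_+$ is bounded in $L^2$. Equation (4.4) is uniformly elliptic on its support, so Caccioppoli's inequality bounds it in $W^{1,2}$.

By the Courant–Lebesgue lemma, around each point there is a circle of radius in $(\delta,\sqrt\delta)$ on which $\min(u_n,N(t))$ oscillates by at most $C_t|\log\delta|^{-1/2}$. By (4.5) for $\pm u_n$, its oscillation inside the circle exceeds this by at most $C\sqrt\delta$. Thus the functions $\min(u_n,N(t))$ are locally equicontinuous and bounded.

After passing to a subsequence, $s_n$ therefore converges locally uniformly to a continuous function $s:\mathbb D^*\to(0,\infty]$. Put
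$$\Sigma=\{w\in\mathbb D^*:s(w)=\infty\}.$$

Off $\Sigma$, equation (4.2) is locally uniformly elliptic. The De Giorgi–Nash and Schauder estimates, together with (2.3), show that $s_n$ and $h_n$ converge smoothly on $\mathbb D^*\setminus\Sigma$. In particular, $h$ is a local diffeomorphism there.

The functions $b(s_n)$ converge locally uniformly on $\mathbb D^*$ to a continuous function that vanishes on $\Sigma$. Hence
$$h_y=0\ \text{ at every point of }\Sigma.\tag{4.7}$$
So $h$ is constant on vertical arcs in $\Sigma$. We will show that $\Sigma=\emptyset$.

### 4.3. Saturated sets and test functions

Call a relatively closed set $Z\subset\mathbb D^*$ *saturated* if it is a union of vertical trajectories. A *tip* of $Z$ is a zero of $\Phi$ at which exactly one vertical prong lies in $Z$. The closure of a nonempty saturated set without tips contains a vertical line. Since alternative 1 fails, (4.7) gives:
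$$\text{a saturated subset of }\Sigma\text{ without tips is empty.}\tag{4.8}$$

To prove saturation we use, in a natural chart, the function
$$\rho=1-x^2/\delta^2-y^2/L^2,\qquad0<\delta<L.$$
On $\{|y|\ge\delta\}$ we have $|\rho_y|\ge2\delta/L^2$. So for large $m$, and all $\vartheta\in[0,1]$,
$$(\partial_y^2+\vartheta\partial_x^2)\rho_+^m\ge\rho_+^{m-2},\qquad(\partial_y^2+\vartheta\partial_x^2)e^{m\rho}>0\qquad\text{on }\{|y|\ge\delta\}.\tag{4.9}$$

To exclude tips we use the following construction. Let $w_0$ be a tip of a saturated set $Z$. Take a disk $V=B(w_0,r)$ such that $\Phi$ has no other zero in $\overline{B(w_0,2r)}$ and $Z\cap V$ is an initial arc of the prong. This is possible: trajectories in $Z$ approaching $w_0$ between two adjacent prongs would accumulate on both prongs.

Choose a smooth subharmonic function $\psi$ on $B(w_0,2r)$ that vanishes on $V$ and grows rapidly at the boundary. For large $n$, the metric $e^\psi|\Phi_n||dw|^2$ is complete and nonpositively curved, with cone angles greater than $2\pi$. So it is CAT(0) [5, II.4.1].

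Fix $p\in Z\cap V$, and a point $p'$ on the prong strictly between $w_0$ and $p$. Let $d_n$ be the distance from $p$ in this metric. Along any unit speed geodesic, $(d_n^2)''\ge2$ in the sense of distributions. This applies in particular to horizontal and vertical arcs of $\Phi_n$ in $V$. The $d_n$ are uniformly Lipschitz on $V$.

For a small fixed $\delta_0>0$ put $\omega_n=(d_n^2-\delta_0^2)_+$. For large $n$, it vanishes on a fixed neighbourhood $U$ of $p$, and is bounded below by a positive constant on a fixed neighbourhood $U'$ of $p'$.

Choose $0\le\chi\in C_c^\infty(V)$ equal to $1$ on an open neighbourhood $W$ of the arc $[w_0,p]$, with $Z\cap\operatorname{supp}\chi\subset[w_0,p]\cup U$. Shrink $U'$ so that $U'\subset W$. Then
$$T=\operatorname{supp}\chi\setminus(W\cup U)\ \text{ is a compact subset of }\mathbb D^*\setminus Z.\tag{4.10}$$
Our test function at the tip is $\chi\omega_n$.

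### 4.4. Case (A): $\Sigma$ is empty

The hypothesis that $\Psi'$ is unbounded enters through
$$\int_1^\infty M(t)e^{-t}dt=\int_1^\infty M'(t)e^{-t}dt=\frac12\Big[\log\big(e^{-t}F'(t)\big)\Big]_1^\infty=\infty.\tag{4.11}$$
In particular, $M(t)\to\infty$.

**Step A1.** *If $M(s_n)_+$ is bounded in $L^1$ near $w_1\in\mathbb D^*$, then $w_1\notin\Sigma$.*

Suppose $w_1\in\Sigma$. Work in small natural disks $B_r\subset B_{2r}$ centred at $w_1$. By Chebyshev's inequality there is $t_0>1$, independent of $n$, such that $s_n$ takes a value below $t_0$ on $\partial B_{r'}$ for a set of radii $r'\in(r/2,r)$ of measure at least $r/4$.

Fix $t_1>t_0$. For large $n$, (4.6) shows that $s_n$ also exceeds $t_1$ somewhere on each of these circles. So for each $t\in[t_0,t_1]$, the set $\{s_n=t\}\cap B_r$ has length at least $r/4$.

Put
$$\theta(t)=M(t)e^{-t}\mathbf 1_{[t_0,t_1]}(t),\qquad\Theta(t)=\int_1^t\theta,\qquad I=\int\theta.$$
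Put also $\widetilde M(t)=\int_1^t\Theta\,dM$ and $\widetilde N(t)=\int_1^t\Theta\,dN$. By (4.1), $0\le\widetilde N\le\widetilde M\le IM_+$.

Let $0\le\zeta\in C_c^\infty(B_{2r})$ equal $1$ on $B_r$. Test (4.2) with $\zeta\Theta(s_n)$ and use (4.1):
$$\int_{B_r}\theta(s_n)e^{-s_n}|\nabla s_n|^2\le\int\Big(\widetilde N(s_n)\zeta_{xx}+\widetilde M(s_n)\zeta_{yy}-\mathsf k\,ab\,\zeta\,\Theta(s_n)\Big)\le CI.$$
By the coarea formula and the Cauchy–Schwarz inequality,
$$\Big(\frac{rI}4\Big)^2\le\Big(\int_{B_r}\theta(s_n)|\nabla s_n|\Big)^2\le CI\int_{B_r}M(s_n)_+\le C'I.$$
The constant $C'$ does not depend on $t_1$. Letting $t_1\to\infty$ contradicts (4.11).

**Step A2.** *$\Sigma$ is saturated.*

Centre a natural chart at a point outside $\Sigma$, and suppose it contains $\{0\}\times[-L,L]$. Choose $\delta$ so small that the chart contains $\{\rho\ge0\}$ and the square $\{|x|,|y|\le\delta\}$ misses $\Sigma$. Testing (4.2) with $\zeta=\rho_+^m$ gives
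$$\int M(s_n)\zeta_{yy}+N(s_n)\zeta_{xx}\le C.$$
The integrand is uniformly bounded where $|y|\le\delta$ or $s_n\le1$. Elsewhere $0\le N\le M$, so by (4.9) it is at least $M(s_n)\rho_+^{m-2}$. Hence $\int M(s_n)_+\rho_+^{m-2}\le C$.

By Step A1, the segment $\{0\}\times(-L,L)$ misses $\Sigma$. So the complement of $\Sigma$ is both open and closed along each vertical trajectory.

**Step A3.** *$\Sigma$ has no tip.*

Suppose it has one, and use the construction of §4.3 with $Z=\Sigma$. Now let $\Theta$ be smooth and nondecreasing, equal to $0$ on $[0,1]$ and to $1$ on $[2,\infty)$. Define $\widetilde M$ and $\widetilde N$ from $\Theta$ as before. Put
$$\sigma_n=\operatorname{div}\big(\Theta(s_n)A_n\nabla u_n\big)=\Theta(s_n)r_n+\Theta'(s_n)A_n\nabla u_n\cdot\nabla s_n.$$
We claim that $\sigma_n$ is bounded in $L^1(V)$. The last term is nonnegative, so it suffices to bound its integral.

By (2.2), $\sinh s_n$ is $|\Phi_n|$ times a smooth positive function. As $s\to0$, we have $N'(s)=1/(2s)+O(1)$ and $\kappa\to1$. So the flux of $A_n\nabla u_n$ through a small circle about a zero of order $j$ tends to $\pi j$. Let $j_0$ be the order of $\Phi$ at $w_0$. For large $n$ the divergence theorem gives
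$$\int_V\Theta'A_n\nabla u_n\cdot\nabla s_n=\int_V(1-\Theta)r_n-\int_{\partial V}(1-\Theta)A_n\nabla u_n\cdot\nu+\pi j_0.$$
The boundary integrand is supported in $\partial V\cap\{s\le3\}$, near which the convergence is smooth. This proves the claim.

The functions $\widetilde M(s_n)$ and $\widetilde N(s_n)$ are smooth, nonnegative, and zero near the zeros of $\Phi_n$. So
$$\int_V\sigma_n\,\chi\omega_n=\iint\widetilde N(s_n)(\chi\omega_n)_{xx}+\widetilde M(s_n)(\chi\omega_n)_{yy},$$
where the second derivatives are measures. The left side is bounded. On the right, the terms containing derivatives of $\chi$ are supported in $T$, so they are bounded by (4.10). The remaining terms are nonnegative, and $(\omega_n)_{yy}\ge2$ on $U'$.

Hence $\int_{U'}\widetilde M(s_n)\le C$. Since $M_+\le\widetilde M+M(2)$, Step A1 gives $p'\notin\Sigma$, a contradiction.

By (4.8), $\Sigma=\emptyset$ in case (A).

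### 4.5. Case (B): $\Sigma$ is empty

For a nonconstant real affine function $\ell$ on $\mathbb C$, put $v=\ell\circ h$ and $v_n=\ell\circ h_n$. Each $v_n$ solves (4.3).

**Step B1.** *Let $O\subset\mathbb D^*$ be open, with $\{v=0\}\cap O\subset\Sigma$. On each vertical arc in $O$, the function $v$ is positive everywhere or nowhere.*

Centre a natural chart in $O$ at a point where $v>0$, and suppose it contains $\{0\}\times[-L_0,L_0]$. As in Step A2, it suffices to show that $v$ has no zero on the open segment.

Suppose it has one. Take $\delta$ small, with $v>0$ on the square $\{|x|,|y|\le\delta\}$. Let $L$ be the least value for which the ellipse $\{\rho\ge0\}$ contains a zero $w_1$ of $v$. Then $w_1$ is on the boundary of the ellipse, and $|y(w_1)|>\delta$.

Choose $c>0$ such that $v\ge c(e^{m\rho}-1)$ on the square. Apply the minimum principle to $v_n-c(e^{m\rho}-1)$ on the two caps $\{\rho>0,\ |y|>\delta\}$, using (4.9). In the limit, $v\ge c(e^{m\rho}-1)$ on the whole ellipse. So $v$ grows at least linearly along the vertical segment entering the ellipse at $w_1\in\Sigma$. This contradicts (4.7).

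**Step B2.** *$h(\mathbb D)\subset X$.*

Otherwise, by convexity, we can choose $\ell>0$ on $X$ such that $v\ge0$ has a zero in $\mathbb D$. The $v_n$ have no interior minima, so $v$ vanishes somewhere on every small circle about that zero. Thus $Z=\{v=0\}\cap\mathbb D^*$ is nonempty. It lies in $\Sigma$, because $h$ is open on $\mathbb D^*\setminus\Sigma$. By Step B1 it is saturated, so by (4.8) it has a tip.

Use the construction of §4.3. By (4.10) there is $c>0$ with $v_n>c\chi\omega_n$ on $T$ for large $n$. We claim that $v_n\ge c\chi\omega_n$ everywhere.

If not, the difference has a negative minimum at a point $w_*\in W$ with $\omega_n(w_*)>0$. So $v_n-cd_n^2$ has a local minimum at $w_*$.

* If $\Phi_n(w_*)\ne0$, then $(v_n)_{xx}$ and $(v_n)_{yy}$ are both at least $2c$ at $w_*$. This contradicts (4.3).
* If $\Phi_n(w_*)=0$, then $d_n^2(w)-d_n^2(w_*)=O(|w-w_*|^{3/2})$, so $\nabla v_n(w_*)=0$. This is impossible, since $h_n$ is a diffeomorphism.

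The claim gives $v(p')>0$, contradicting $p'\in Z$.

So $h:\mathbb D\to X$ is proper and onto. The set $S_0=h(\{\Phi=0\})$ is locally finite in $X$, and $S=S_0\cup h(\Sigma)$ is closed in $X$. Since $h$ is a uniform limit of injective maps, a point at which $h$ is a local diffeomorphism is the only point of its fibre. Hence $h^{-1}(S)=\Sigma\cup\{\Phi=0\}$, and $f_n$ converges smoothly on $X\setminus S$.

**Step B3.** *$S$ contains no line segment.*

Otherwise there is a disk $D\subset X\setminus S_0$, with centre $c$, whose diameter $\{\ell=0\}\cap D$ lies in $S$. Step B1 applies in $O=h^{-1}(D)$. By properness there is $w_1\in\partial\{v>0\}$ with $h(w_1)=c$.

By Step B1, the maximal vertical arc in $O$ through $w_1$ lies in $\partial\{v>0\}\cap O\subset\Sigma$. By (4.7) it stays in the compact set $h^{-1}(c)\subset O$. It is therefore a whole vertical line contained in a compact set, which is impossible.

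**Step B4.** *$S=S_0$.*

Suppose $z_0=h(w_1)\notin S_0$ with $w_1\in\Sigma$. Take a disk $D=B(z_0,2r)$ with $\overline D\subset X\setminus S_0$. For large $n$ the sets $f_n(\overline D)$ lie in a fixed compact subset of $\mathbb D^*$. So $y_n=y\circ f_n$ is single-valued on $D$. Normalise it to vanish at $z_n=h_n(w_1)$.

We have $|\nabla y_n|=1/b$, and
$$\int_D|\nabla y_n|=\iint_{f_n(D)}a\,dx\,dy\le C.$$
So $y_n$ has bounded oscillation on some circle about $z_0$ of radius in $(r,2r)$. As $y_n$ has no critical points, $|y_n|\le C$ on $B(z_0,r)$.

Write $\nabla y_n(z_n)=\mathbf e_n/b_n$ with $|\mathbf e_n|=1$. Then $b_n\to0$, and we may assume $\mathbf e_n\to\mathbf e$. Consider
$$\mathbf e_n\cdot(z-z_n)-b_n\,y_n(z).$$
These functions converge to $\mathbf e\cdot(z-z_0)$, uniformly on $B(z_0,r)$ and in $C^1_{\rm loc}$ off $S$. Each solves the linear elliptic equation (4.3), transported to $D$, and vanishes at $z_n$ together with its gradient. By the Hartman–Wintner theorem [9] and the maximum principle, each has at least four zeros on every circle in $D$ surrounding $z_n$.

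If neither of the points $z_0\pm ir'\mathbf e$ were in $S$, there would be exactly two zeros on $\partial B(z_0,r')$ for large $n$. So for every $r'\in(0,r)$ one of these two points is in $S$. Since $S$ is closed, it contains a segment, contrary to Step B3.

Thus $S$ is locally finite. For a small disk $D$ about a point of $S$, the $s_n$ are bounded on $f_n(\partial D)$. By (4.5), with $r_n=0$, they are bounded on $f_n(D)$. Hence $\Sigma=\emptyset$ in case (B).

### 4.6. End of the proof of Proposition 9

Since $\Sigma=\emptyset$, (4.6) bounds $s_n$ near the zeros of $\Phi$ as well. So the $h_n$ are locally uniformly quasiconformal. Their nonconstant limit $h$ is then a locally quasiconformal homeomorphism of $\mathbb D$ into $X$. It is onto, because $h(\overline{\mathbb D})=\overline X$ and $h(\partial\mathbb D)=\partial X$.

The convergence is smooth off the zeros of $\Phi$. So (1.1) passes to the limit, and by dominated convergence so does (3.1). By Lemma 7, $h$ is a smooth diffeomorphism. ∎

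## 5. Proof of Theorem 1

**Step 1: polygons.** Fix $P$, and apply Proposition 9 to the maps of Proposition 8 as $k\to\infty$. The limit $\Phi$ lies in the finite-dimensional space $Q_P$. The limit $h$ is monotone on $\partial\mathbb D$ and injective on $P$. By Lemma 4, it takes different values at the two ends of any vertical line. So alternative 2 holds. By Fatou's lemma, $h^{-1}$ has finite energy.

Thus every $\mathcal A_P$ contains a smooth diffeomorphism that is critical for $\Psi$.

Choose $P_1\subset P_2\subset\cdots$ with dense union, and let $f_n\in\mathcal A_{P_n}$ be such maps. By (2.8) with $\varepsilon=0$, the energies $E_n=E(f_n)$ are nondecreasing and bounded by $\inf_{\mathcal H(\phi)}E$. Let $E_\infty$ be their limit.

**Step 2: the $\Phi_n$ are locally bounded.** We claim that there are $g\in\mathcal H(\phi)$ and $\varepsilon:\mathbb D\to(0,1]$ such that
$$\log\varepsilon\in L^1_{\rm loc}(\mathbb D),\qquad\int_XF(s_g+\varepsilon\circ g)\,\eta<\infty.$$

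* In case (i), take any $g$ and $\varepsilon\equiv1$.
* In case (ii), take any $g$ and $\varepsilon=\exp(-\alpha s_{g^{-1}})$. The integral is finite because $\cosh^\alpha(s+e^{-\alpha s})\le\cosh^\alpha s+\alpha e^\alpha$. By Gill's theorem [7], exponential integrability of $K_g$ implies $K_{g^{-1}}\in L^\beta_{\rm loc}$ for some $\beta>0$. Hence $\log\varepsilon\in L^1_{\rm loc}$.
* In case (iii), take $g$ locally quasiconformal. Choose $\varepsilon$ continuous and so small that $F(s_g+\varepsilon\circ g)\le F(s_g)+1$.

Now (2.8) gives $\int\varepsilon|\Phi_n|\le C$. For a disk $B\Subset\mathbb D$ with centre $w$, subharmonicity gives
$$\log|\Phi_n(w)|\le\frac1{|B|}\int_B\log|\Phi_n|\le\frac1{|B|}\int_B\Big(\varepsilon|\Phi_n|+\log\frac1\varepsilon\Big).$$
So the $\Phi_n$ are locally bounded, and Proposition 9 applies. Its limit satisfies $h=\phi^{-1}$ on $\partial\mathbb D$.

**Step 3: no vertical line collapses.** Suppose $\Phi\not\equiv0$ and $h\equiv c$ on a vertical line $\Gamma$. Then $c\in\partial X$, and both ends of $\Gamma$ converge to $\phi(c)$. So $\overline\Gamma$ bounds a Jordan domain $\Omega\subset\mathbb D$. Since $h_n$ is open,
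$$\operatorname{diam}h_n(\Omega)=\operatorname{diam}h_n(\partial\Omega)\to0.$$
Thus $h\equiv c$ on $\Omega$.

Fix a closed disk $B\subset\Omega$. Apply (2.5) with $f=f_n$ and $g=f_m$, where $m>n$ and $n$ is large. With (2.1), this gives
$$\int_B|\Phi_n|\le E_m-E_n+2\int_{B^*_{n,m}}|\Phi_n|.$$
As $m\to\infty$, the sets $h_m(B)$ shrink to $c$. So a regular vertical trajectory $\beta$ of $\Phi_n$ can lie in $B^*_{n,m}$ for infinitely many $m$ only if $h_n(\beta)$ ends at $c$. By Lemma 5 and dominated convergence, the last integral tends to $0$.

Hence $\int_B|\Phi_n|\le E_\infty-E_n\to0$. This forces $\Phi\equiv0$, a contradiction.

So alternative 2 holds. The map $h$ is a homeomorphism of $\overline{\mathbb D}$ onto $\overline X$, and a smooth diffeomorphism inside. Put $f=h^{-1}$.

**Step 4: minimality and uniqueness.** If $\Phi\equiv0$, then $f$ is conformal, and it is clearly the unique minimiser. Otherwise let $g\in\mathcal H(\phi)$, and let $\Delta_n$ be the function of Lemma 6 for the pair $f_n,g$. By (2.4) with $\varepsilon=0$,
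$$E(g)\ge E(f_n)+\int_XR_n\,\eta,\qquad R_n=F(s_g)-F(s_{f_n})-F'(s_{f_n})(\Delta_n-1).$$
By (2.1), $R_n\ge0$. Also $R_n$ converges a.e. to the corresponding quantity $R$ for the pair $f,g$. Fatou's lemma gives
$$E(g)\ge E(f)+\int_XR\,\eta.$$
So $f$ belongs to $\mathcal H(\phi)$ and minimises $E$.

If $g$ is also a minimiser, then $R=0$ a.e. By the equality case of (2.1), $s_g=s_f$ and $\Delta=1$ a.e. So $Dg$ and $Df$ have the same distortion and the same direction of maximal stretch, that is, $\mu_g=\mu_f$. By Weyl's lemma, $g\circ h$ is holomorphic. It is the identity on $\partial\mathbb D$, so $g=f$. ∎

## 6. Proof of Theorem 2

We use the standard compactness theorem for exponentially integrable distortion; see [1, Chapters 20–21] and [14, §1.4].

**(C)** *Let $g_n$ be finite distortion homeomorphisms of $\overline{\mathbb D}$ with $\int e^{K_{g_n}}$ bounded. Suppose their boundary values converge uniformly to a homeomorphism. Then a subsequence converges uniformly to a finite distortion homeomorphism $g$. Moreover, $\int_U\theta(K_g)\le\liminf\int_U\theta(K_{g_n})$ for every open $U$ and every nonnegative, convex, nondecreasing $\theta$.*

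Put $B=\{|z|<1/2\}$. We will choose thin open sectors $V_1,V_2,\dots$ with vertex $0$, inside preassigned disjoint sectors.

Given $V_j$, take a closed disk $T_j\subset V_j\cap\{|w|<1/4\}$. By Runge's theorem there are polynomials close to $1$ on $T_j$ and close to $0$ on $\overline{\mathbb D}\setminus V_j$. So there is a polynomial $\Phi_j$ with
$$(1-e^{-1})\int_{T_j}|\Phi_j|>e^{2j}\int_{\mathbb D\setminus V_j}|\Phi_j|.\tag{6.1}$$

Let $h_j$ be the quasiconformal self-map of $\mathbb D$ that fixes $1,i,-1$ and has Beltrami coefficient
$$\tanh(l/2)\,\overline{\Phi_l}/|\Phi_l|\ \text{ on }V_l\cap\mathbb D\quad(l\le j),\qquad0\ \text{ elsewhere.}$$
Put $f_j=h_j^{-1}$, with $h_0=f_0=\mathrm{id}$.

**Claim.** *Suppose $|h_j-\mathrm{id}|\le1/4$. If a quasiconformal map $g$ has the same boundary values as $f_j$, and $s_g\le j$ a.e., then $\operatorname{ess\,sup}_Bs_g>j-1$.*

Suppose not. The map $\xi=f_j\circ g^{-1}$ is the identity on $\partial\mathbb D$. In natural coordinates of $\Phi_j$, the crossing argument for (2.6) gives $\|\Phi_j\|\le\int\lambda|\Phi_j|$; this is the classical inequality of [18]. By the Cauchy–Schwarz inequality and the chain rule,
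$$\|\Phi_j\|\le\int\lambda^2|\Phi_j|\le\int|\nabla(x\circ f_j)|^2e^{s_g}.$$
Change variables by $f_j$. The measure $|\nabla(x\circ f_j)|^2$ becomes $e^{-j}|\Phi_j|$ on $V_j$, and at most $e^j|\Phi_j|$ elsewhere. Since $h_j(T_j)\subset B$,
$$\|\Phi_j\|\le\int_{(V_j\cap\mathbb D)\setminus T_j}|\Phi_j|+e^{-1}\int_{T_j}|\Phi_j|+e^{2j}\int_{\mathbb D\setminus V_j}|\Phi_j|.$$
This contradicts (6.1), and the claim follows.

Fix a smooth convex function $\psi$ that vanishes on $(-\infty,0]$ and is positive on $(0,\infty)$. There are $L_j,\delta_j>0$ such that every finite distortion homeomorphism $g$ of $\overline{\mathbb D}$ with
$$\int_{\mathbb D}\Big(e^{K_g}+L_j\psi(K_g-\cosh j)\Big)\le j,\qquad\sup_{\partial\mathbb D}|g-f_j|\le\delta_j\tag{6.2}$$
satisfies $\operatorname{ess\,sup}_Bs_g>j-1$. Otherwise, letting $L_j\to\infty$ and $\delta_j\to0$ and applying (C) would produce a map violating the claim.

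We now make the choices inductively. Put
$$\Psi^{(j)}(t)=e^t+\sum_{l\le j}L_l\,\psi(t-\cosh l),$$
and let $E^{(j)}$ be the corresponding energy.

As the angle of $V_j$ tends to $0$, the coefficient of $h_j$ tends in measure to that of $h_{j-1}$, with a fixed bound on the distortion. This is uniform in the choice of $\Phi_j$. By the continuity and area distortion theorems for quasiconformal maps [1], $h_j\to h_{j-1}$ and $f_j\to f_{j-1}$ uniformly. The areas of $h_j(V_l\cap\mathbb D)$ tend to those of $h_{j-1}(V_l\cap\mathbb D)$ for $l<j$, and to $0$ for $l=j$. So we can choose $V_j$ so thin that
$$\|h_j-h_{j-1}\|_\infty+\|f_j-f_{j-1}\|_\infty\le2^{-j}\min\{\tfrac14,\delta_1,\dots,\delta_{j-1}\}$$
and
$$E^{(j-1)}(f_j)\le E^{(j-1)}(f_{j-1})+2^{-j}.$$
Then $|h_j-\mathrm{id}|\le1/4$, and we choose $L_j$ and $\delta_j$ as above.

Let $\Psi=\lim\Psi^{(j)}$. The sum is locally finite, so $\Psi$ is smooth and convex, with $\Psi'>0$ and $\Psi(t)\ge e^t$. It agrees with $\Psi^{(j-1)}$ on $[1,\cosh j]$. Hence $E(f_j)\le E(\mathrm{id})+1$.

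The $f_j$ converge uniformly to a homeomorphism $f_\infty$ with $\|f_\infty-f_j\|_\infty\le\delta_j$. Put $\phi=f_\infty|_{\partial\mathbb D}$. By (C), $f_\infty\in\mathcal H(\phi)$ and $E$ attains its minimum on $\mathcal H(\phi)$.

Any $g\in\mathcal H(\phi)$ satisfies (6.2) for all $j\ge E(g)$. So its distortion is unbounded in $B$. ∎
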